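\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb A}\newcommand{\BH}{\mathbb H}\newcommand{\BF}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm O}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\n}{\mathbf n}\newcommand{\bV}{\mathbf V}\newcommand{\bW}{\mathbf W}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\lt}{\leftarrow}
\newcommand{\hf}{\tfrac12}
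\renewcommand{\Re}{\mathrm{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Multiplicity One for Orthogonal Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Automorphic descent, Eisenstein series, Bessel coefficients, multiplicity one}

\begin{abstract}
Let $F$ be a global function field of odd characteristic and let $V$ be a quadratic space over $F$. We prove that a cuspidal representation of $\OO(V)(\BA)$ which is tempered at one unramified place occurs with multiplicity one. We assume no genericity, and put no restriction on the form $V$ or on the ramification. The proof is by automorphic descent. It uses neither endoscopy nor the local Langlands correspondence for orthogonal groups.
\end{abstract}
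\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $F$ be a global function field of odd characteristic, with adele ring $\BA$. Let $V$ be a non-degenerate quadratic space over $F$, of dimension at least $3$. For an irreducible representation $\pi$ of $\OO(V)(\BA)$, denote by $m(\pi)$ its multiplicity in the space of cusp forms. Our goal is to show that $m(\pi)\le 1$ when $\pi$ is tempered.

The automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS11} starts with a self-dual representation $\tau$ of a general linear group, and builds a globally generic cuspidal representation of a classical group which lifts to $\tau$. The double descent of Ginzburg and Soudry \cite{GS} removes the genericity. Over a number field, it yields a multiplicity free module which accounts for every isomorphism class lifting to a cuspidal $\tau$. Neither construction tells whether a second copy of one of these representations lies elsewhere in the cuspidal spectrum. The argument with Whittaker coefficients, which settles this for $\GL_n$, does not apply, since a tempered cusp form may have none. At this point \cite{GS} appeals to Arthur's multiplicity formula.

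Over number fields, multiplicity one for generic parameters is due to Arthur \cite{A} and Atobe--Gan \cite{AG} for quasi-split orthogonal groups, and to Ishimoto \cite{I} and Chen--Zou \cite{CZ} for the others. These results all rest on the stabilization of the twisted trace formula, which is not in the literature for function fields. There, V.~Lafforgue \cite{VL} decomposes the cusp forms according to Langlands parameters, without determining multiplicities, and Lomel\'{\i} \cite{Lo} lifts the generic ones. We know of no multiplicity one theorem in this setting for orthogonal groups of general rank. We show that descent can give one.

\begin{thm}\label{main}
Let $\pi$ be an irreducible cuspidal representation of $\OO(V)(\BA)$ which is tempered at one place where it is unramified. Then $m(\pi)=1$.
\end{thm}

\begin{cor}\label{corSO}
Let $\pi_0$ be an irreducible cuspidal representation of $\SO(V)(\BA)$ which is tempered at one place where it is unramified. If $\dim V$ is odd, it has multiplicity one. If $\dim V$ is even, it has multiplicity at most two, and multiplicity one unless it is isomorphic to its conjugate by a rational reflection.
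\end{cor}

These are the bounds predicted by Arthur's conjecture. We do not treat non-tempered representations, nor the part of the conjecture which says which representations occur.

The proof is by induction on $\dim V$. Let $\tau$ be the lift of $\pi$, on $\GL_k$. We choose a hyperplane $W\subset V$, and a tempered cuspidal representation $\sigma$ of $\OO(W)(\BA)$ with which one copy of $\pi$ has a nonzero period. Let $\eta$ be the lift of $\sigma$. Every copy $\iota$ of $\pi$ gives a residue of the Eisenstein series induced from
\[
\tau|\det|\times\eta|\det|^{1/2}\otimes\pi .
\]
A Bessel coefficient $\cD$ descends this residue to $\OO(W\oplus\BH^k)$, where $\BH$ is the hyperbolic plane. A second one, $\cB$, brings it back to $\OO(V)$. We then combine two facts.
\begin{enumerate}
\item The result of the two descents is orthogonal to every copy of $\pi$ which is orthogonal to $\iota$ (Prop.~\ref{orth}). It follows that the first descent contains the Langlands quotient $J$ of $\tau|\det|^{1/2}\otimes\sigma$ for every $\iota$, in a way which remembers $\iota$.
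\item Every copy of $J$ obtained in this way is a residue built from a copy of $\sigma$ (Prop.~\ref{rigid}). Otherwise an intertwining operator attached to cuspidal data on a maximal parabolic subgroup would have a double pole.
\end{enumerate}
Since $\sigma$ has only one copy, the same is then true of $\pi$.

Several tools come from earlier work. Descent from residues with non-generic cuspidal data is the twisted descent of Jiang and Zhang \cite{JZ}. Root exchange, the formula for the constant terms of a descent, and the model for Sec.~5 are from \cite{GRS11}. The metaplectic group appears in Sec.~6 as in the raising of nilpotent orbits of Jiang, Liu and Savin \cite{JLS}. Using orders of poles to test cuspidality is an idea of M\oe glin \cite{M}, and the choice of $\sigma$ is in the spirit of Harris and Li \cite{HL}. The Rankin--Selberg integrals are those of \cite{GPSR, JZ}. Since these are treated in characteristic zero, we compute them again in Sec.~8. There we derive them from the doubling integral, following ideas of Murase--Sugano \cite{MS} and Ginzburg--Soudry \cite{GS2}.

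\section{Preliminaries and notation}

\noindent{\bf 1. The groups.}
Let $\BF_q$ be the constant field of $F$, and fix a nontrivial character $\psi$ of $F\backslash\BA$. We write $[G]=G(F)\backslash G(\BA)$. Functions on adele groups are right invariant under a compact open subgroup. Quadratic spaces are non-degenerate, with form $\la\,,\ra$, and $Q(u)=\hf\la u,u\ra$.

Denote by $\cA_0(U)$ the space of cusp forms on $[\OO(U)]$. For $\dim U\geq3$, cusp forms have compact support, and those of a given level form a finite dimensional space. For an irreducible $\kappa$ put $\cM(\kappa)=\Hom(\kappa,\cA_0(U))$. This space has a Hermitian product, defined by $\la\iota\varphi,\iota'\varphi'\ra=\la\iota,\iota'\ra\la\varphi,\varphi'\ra$.

For $x$ isotropic and $u\perp x$, put
\[
\n_x(u)y=y+\la y,x\ra u-\la y,u\ra x-Q(u)\la y,x\ra x .
\]
This is additive in $u$, and $\n_x(u)=\n_u(-x)$ if $u$ is isotropic. A \emph{chain} is a basis $x_1,\dots,x_l$ of an isotropic subspace, with dual isotropic vectors $x_i^*$. Let $U_i$ be the orthogonal complement of $x_1,x_1^*,\dots,x_i,x_i^*$. For a function $\xi$ on $[\OO(U)]$ and $z\in U_l(F)$, put $x_{l+1}=z$ and
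\begin{equation}\label{coef}
\xi[x_1,\dots,x_l;z](g)=\int_{\prod[U_i]}\xi\big(\n_{x_1}(u_1)\cdots\n_{x_l}(u_l)g\big)\,\psi^{-1}\Big(\sum_i\la u_i,x_{i+1}\ra\Big)du .
\end{equation}
For $z$ anisotropic this is a Bessel coefficient of \emph{depth} $l$, and it is a function on $[\OO(z^\perp\cap U_l)]$. For $z=0$ it is the Whittaker coefficient on $\GL_l$ of a constant term. For $z\ne0$ isotropic,
\begin{equation}\label{expand}
\xi[x_1,\dots,x_l;z]=\sum_{z'\in U_{l+1}(F)}\xi[x_1,\dots,x_l,z;z'] .
\end{equation}
Rescaling the vectors only translates $\xi$ by a rational torus element, and we do so freely.

\medskip
\noindent{\bf 2. Lifts.}
Let $\kappa\subset\cA_0(U)$ be irreducible. By \cite[Th.~12.3]{VL}, applied to $\SO(U)$, there is a semisimple $\ell$-adic Galois representation of dimension $2[\hf\dim U]$ which matches the Satake parameters of $\kappa$ at the unramified places. It is symplectic if $\dim U$ is odd. If $\dim U$ is even it is orthogonal, and its determinant is the discriminant character. We take $\ell$ odd and fix $\overline{\mathbb Q}_\ell\cong\mathbb C$.

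By \cite{LL}, irreducible $\ell$-adic representations correspond to cuspidal representations of general linear groups, compatibly with the local correspondence, and the unitary cuspidal ones are tempered everywhere. Thus $\kappa$ has a unique \emph{lift} $\boxplus_j\,\rho_j|\cdot|^{x_j}$, with $\rho_j$ unitary cuspidal and $x_j$ real. Here $|\cdot|$ stands for $|\det|$. We call $\kappa$ \emph{pure} if all $x_j=0$. This holds if and only if $\kappa$ is tempered at one unramified place.

Let $S$ be a nonempty finite set of places containing all ramification. By \cite{D}:
\begin{itemize}
\item[(L)] If $r$ is semisimple and pure of weight $0$, then $L^S(s,r)$ has no zeros in $\Re\,s>\hf$. In $\Re\,s\ge\hf$ its poles lie on $\Re\,s=1$. The order of the pole at $s=1$ is the multiplicity of the trivial representation in $r$.
\end{itemize}
Put $r_U=\mathrm{Sym}^2$ if $\dim U$ is odd, and $r_U=\wedge^2$ if it is even.

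\medskip
\noindent{\bf 3. Eisenstein series.}
Let $\dim U\ge3$, let $\rho_1,\dots,\rho_t$ be unitary cuspidal, and let
\[
I(s)=\Ind(\rho_1|\cdot|^{s_1}\times\cdots\times\rho_t|\cdot|^{s_t}\otimes\kappa).
\]
We have Eisenstein series $E(f,s)$, and intertwining operators $M(w,s)$ indexed by signed permutations $w$. We use the following facts from \cite[Ch.~II, IV]{MW}. They pass from special orthogonal to orthogonal groups by restriction.
\begin{itemize}
\item[(E1)] $M(w'w,s)=M(w',ws)M(w,s)$. The cuspidal constant terms of $E(f,s)$ are the $M(w,s)f$. A polynomial which clears the poles of all of these near a point clears the poles of $E(f,s)$ there.
\item[(E2)] The rank one operators $M(s;\rho,\kappa)$ and $M(s;\rho,\rho')$ are holomorphic and invertible on $\Re\,s=0$. Here the second acts on $\rho|\cdot|^s\times\rho'$. Their poles at real $s>0$ are simple, and occur only if $\rho\cong\rho^\vee$, respectively $\rho\cong\rho'$.
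\item[(E3)] On sections which are spherical outside $S$, these operators are the products of the local operators at $S$ with
\begin{align*}
c^S(s;\rho,\kappa)&=\frac{L^S(s,\rho\times\kappa)L^S(2s,\rho,r_U)}{L^S(s+1,\rho\times\kappa)L^S(2s+1,\rho,r_U)},\\
c^S(s;\rho,\rho')&=\frac{L^S(s,\rho\times\rho'^\vee)}{L^S(s+1,\rho\times\rho'^\vee)} .
\end{align*}
Let $w_*$ reverse the order and change all signs. The corresponding factor of $M(w_*,s)$ is
$\prod_ic^S(s_i;\rho_i,\kappa)\prod_{i<j}c^S(s_i+s_j;\rho_i,\rho_j^\vee)$.
At each $v\in S$, a section supported in the open cell makes $M_v(w_*,s)f_v(1)$ a nonzero constant. So $M(w_*,s)$ has at least the poles of this factor.
\end{itemize}

\medskip
\noindent{\bf 4. Exchanging roots.}
We use \cite[Lemma 7.1]{GRS11} in the following form.

\begin{lem}\label{exch}
Let $\cU,\cU'$ be unipotent $F$-subgroups, with characters $\chi,\chi'$ of $[\cU],[\cU']$ which agree on $C=\cU\cap\cU'$. Assume that $C$ is normal in both, with vector groups as quotients. Assume that $[\cU,\cU']\subset C$, and that $\chi([\cdot,\cdot])$ pairs the two quotients perfectly. Let $L$ normalize both groups and fix both characters. Then for every $\xi$ there is a finite linear combination $\xi'$ of its right translates, such that
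\[
\xi^{\cU,\chi}(m)=\delta(m)\,\xi'^{\,\cU',\chi'}(m),\qquad m\in L(\BA).
\]
Here $\delta(m)^{-1}$ is the modulus of $y\mapsto m^{-1}ym$ on $(\cU/C)(\BA)$.
\end{lem}
\begin{proof}
Expanding $\xi^{C,\chi}$ along $\cU'/C$ gives $\sum_{y\in(\cU/C)(F)}\xi^{\cU',\chi'}(yg)$. Hence
\[
\xi^{\cU,\chi}(m)=\delta(m)\int_{(\cU/C)(\BA)}\xi^{\cU',\chi'}(my)\chi^{-1}(y)\,dy .
\]
Since $\xi$ is fixed by an open subgroup of $\cU'(\BA)$, the integrand is supported in a compact set independent of $m$.
\end{proof}

The hypotheses are symmetric in $\cU$ and $\cU'$. We write $\Lambda\sim\Lambda'$ for two coefficients, viewed as functions on $L(\BA)$, if each is obtained from the other in this way with $\delta=1$.

\section{On the residues of Eisenstein series}

Throughout this section $\kappa\subset\cA_0(U)$ is irreducible and pure, and $\dim U\geq 3$.

\begin{lem}\label{disc}
The summands of the lift of $\kappa$ are distinct and self-dual. They are symplectic if $\dim U$ is odd, and orthogonal if $\dim U$ is even.
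\end{lem}
\begin{proof}
If $\rho$ occurs $\mu$ times, then $c^S(s;\rho^\vee,\kappa)$ has a pole of order $\mu$ at $s=1$, by (L). By (E2) and (E3), $\mu=1$ and $\rho$ is self-dual. The invariant form on the Galois representation is then non-degenerate on each summand.
\end{proof}

We need some control of $\kappa$ at the ramified places.

\begin{prop}\label{expo}
For every $v$, the exponents in the Langlands data of $\kappa_v$ are less than $\hf$.
\end{prop}
\begin{proof}
Suppose that the largest exponent is $x\ge\hf$. Then $\kappa_v$ is the image of the Langlands operator $A$ on $\Ind(\Delta|\cdot|^x\otimes\kappa')$, where $\Delta$ is tempered and the exponents of $\kappa'$ are less than $x$. Let $\delta$ be a discrete series factor of $\Delta$. For a unitary cuspidal $\rho$, let $\mu(\rho)$ be the number of discrete series factors of $\rho_v$ isomorphic to $\delta$.

The operator $M_v(s;\rho_v,\kappa_v)\circ(1\otimes A)$ is a composition of two operators. The first interchanges $\rho_v|\cdot|^s$ and $\Delta|\cdot|^x$. It is $L(s-x,\rho_v\times\Delta^\vee)$ times an operator which is holomorphic and invertible at $s=x$ \cite[I.1]{MW2}. The second, at $s=x$, is the convergent and nonzero Langlands operator of $(\Delta\times\rho_v)|\cdot|^x\otimes\kappa'$. So $M_v(s;\rho_v,\kappa_v)$ has a pole of order at least $\mu(\rho)$ at $s=x$. By (E2), (E3) and (L),
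\begin{equation}\label{zero}
\mathrm{ord}_{s=x}L^S(s,\rho\times\kappa)\ge\mu(\rho)\qquad\text{if }\rho\not\cong\rho^\vee .
\end{equation}

Write the parameter of $\delta$ as $c\otimes\mathrm{Sp}(m)$. Let $r_0$ be the tensor product of the following three representations.
\begin{itemize}
\item The regular representation of a finite Galois extension of $F$ whose completion at $v$ splits an unramified twist of $c$.
\item $\mathrm{Sym}^{m-1}H^1$, normalized to weight $0$, of an elliptic curve with split multiplicative reduction at $v$.
\item A unitary Hecke character $\chi$, unramified at $v$, with $\chi^2$ ramified at a place $v'$ where $\kappa$ and the other two factors are unramified.
\end{itemize}
After multiplying $\chi$ by a unitary power of $|\cdot|$, the restriction of $r_0$ at $v$ contains the parameter of $\delta$. Inertia at $v'$ shows that no constituent of $r_0$ is self-dual. So \eqref{zero} and (L) force $x=\hf$.

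By the Golod--Shafarevich theorem (see \cite{Se}), there is a quadratic extension $F_0/F$, split at $v$ and unramified at $v'$, with an infinite unramified tower $F_0\subset F_1\subset\cdots$ in which the places over $v$ split completely. Put $d_i=[F_i:F]$, and let $r$ be the tensor product of $r_0$ with the lift of $\kappa$. Apply \eqref{zero} to the constituents of $r_0\otimes\Ind_{F_i}^F1$. We find that the $L$-function of $r$ over $F_i$ vanishes at $\hf$ to order at least $d_i$.

We contradict this by the method of Drinfeld and Vl\u adu\c t. Let $C_i/\BF_q$ be the curve of $F_i$. It has at most $\deg v$ geometric components. As $r$ has no invariants under inertia at $v'$, its complete $L$-function over $F_i$ is a polynomial in $q^{-s}$, with inverse roots $q^{1/2}e^{\sqrt{-1}\theta}$. Its degree, and the first Betti number $b_i$ of $C_i$, are $O(d_i)$, since $F_i/F_0$ is unramified. Let
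\[
K_N(\theta)=\sum_{|j|<N}\Big(1-\frac{|j|}N\Big)e^{\sqrt{-1}j\theta}\ge0,\qquad
B_{i,N}=2\sum_{j=1}^{N-1}\Big(1-\frac jN\Big)q^{-j/2}\,\#C_i(\BF_{q^j}).
\]
Sum $K_N$ over the inverse roots. Since $K_N(0)=N$, and all local traces of $r$ are bounded by $\dim r$, we get $Nd_i\le O(d_i)+B_{i,N}\dim r$. Summing $K_N$ over the inverse roots of the zeta function of $C_i$ gives $B_{i,N}\le b_i+O_N(1)$. Thus $Nd_i\le c\,d_i+O_N(1)$, with $c$ independent of $N$ and $i$. This is false for $N>c$ and $i$ large.
\end{proof}

The proposition has two consequences. First, $M_v(s;\rho_v,\kappa_v)$ is holomorphic in $\Re\,s\ge\hf$. Second, for real $s_1\ge\dots\ge s_t\ge\hf$, each local factor of $I(s)$ is a quotient of a standard module. Hence $I(s)$ has a unique irreducible quotient $J$. For self-dual $\rho_i$, this $J$ is also the unique irreducible subrepresentation of $I(-s)$. By the uniqueness of Langlands data, $J$ and the $\rho_i|\cdot|^{s_i}$ determine $\kappa$.

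\begin{prop}\label{res}
Let $\rho_1,\dots,\rho_t$ be distinct self-dual cuspidal representations, of total rank $N$. Let $s_i^0=1$ for $i\le r$ and $s_i^0=\hf$ for $i>r$. Assume that $c^S(s;\rho_i,\kappa)$ has a pole at $s_i^0$ for each $i$, and that $L^S(\hf,\rho_i\times\rho_j)\ne0$ for $i\le r<j$. For $\iota\in\cM(\kappa)$, form the Eisenstein series with $\iota(\kappa)$, and put
\[
R_\iota(f)=\lim_{s\to s^0}\prod_i(s_i-s^0_i)\,E(f,s).
\]
Let $\iota\neq0$, and let $J$ be the irreducible quotient of $I(s^0)$.
\begin{enumerate}
\item $R_\iota$ induces an embedding of $J$ in the square integrable automorphic forms. Its cuspidal constant terms have as data the $\rho_i|\cdot|^{-s_i^0}$, in every order, followed by $\iota(\kappa)$, and no others.
\item The constant term on $\GL_N\times\OO(U)$ takes its values in $\mathfrak r\otimes\iota(\kappa)$. Here $\mathfrak r$ is the irreducible, globally generic space of Eisenstein series induced from the $\rho_i|\cdot|^{-s_i^0}$.
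\item Let $k$ be the total rank of $\rho_1,\dots,\rho_r$, with $0<r<t$. Take the constant term on $\GL_k\times\OO(U\oplus\BH^{N-k})$, and its component with cuspidal support $\rho_1|\cdot|^{-1},\dots,\rho_r|\cdot|^{-1}$ on $\GL_k$. Its values fill the tensor product of the corresponding Eisenstein series on $\GL_k$ with the residual representation attached to $\rho_{r+1},\dots,\rho_t$ and $\iota$.
\end{enumerate}
\end{prop}
\begin{proof}
Factor $M(w,s)$ into rank one operators. Those of type $\GL$ involve non-isomorphic $\rho_i,\rho_j$ at non-negative arguments, so they are holomorphic at $s^0$. Hence $M(w,s)$ has at most simple poles, along $s_i=s_i^0$ for those $i$ whose sign $w$ changes. So the limit exists, and only the elements $w=w_1w_*$, with $w_1$ a permutation, contribute to its cuspidal constant terms. The residue of $M(w_*,s)$ is nonzero by (E3) and (L).

The operator $M(w_1,w_*s^0)$ is invertible. Indeed its factors have argument $0$ or $\hf$. In the latter case the scalar in (E3) is nonzero by assumption. The local operators are then convergent nonzero maps between irreducible representations, since tempered representations of general linear groups whose exponents differ by at most $\hf$ induce irreducibly.

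All exponents are negative, so the residues are square integrable \cite[I.4.11]{MW}. They form a semisimple quotient of $I(s^0)$, which must be $J$. This proves (1).

The constant term of $E(f,s)$ on a maximal Levi subgroup is a sum of Eisenstein series on that subgroup, formed from sections $M(w,s)f$ \cite[II.1.7]{MW}. By the same argument, the limit exists for each term. In (2) only $w_*$ survives. The Whittaker coefficient of $\mathfrak r$ is a product of local Jacquet integrals, divided by finite values of $L^S$ at $1$ and $\frac32$, so it is nonzero. In (3) exactly one $w$ has the stated support. Its term lies in the stated tensor product, which is irreducible, and it is nonzero by (1).
\end{proof}

\section{A first reduction}

If $\dim V=3$, then $\OO(V)=\SO(V)\times\{\pm1\}$, and $\SO(V)$ is an inner form of $\mathrm{PGL}_2$. Theorem \ref{main} is known in this case \cite{JL,BR}. From now on $\dim V\ge4$, the theorem is assumed in smaller dimensions, and $\pi$ is pure.

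Fix $0\ne\iota_1\in\cM(\pi)$ and an anisotropic $e\in V$, and put $W=e^\perp$. If $\dim V$ is odd, then $V$ is isotropic, and we choose $e$ so that $W$ has trivial discriminant. We consider the period $\int_{[\OO(W)]}\varphi\,\overline{\varphi'}$, for $\varphi\in\iota_1(\pi)$ and $\varphi'\in\cA_0(W)$. The next statement is proved in Sec.~8, independently of the rest.

\begin{prop}\label{RS}
Let $\sigma\subset\cA_0(W)$ be irreducible, with nonzero period against $\iota_1(\pi)$. Let $(\kappa,\kappa')$ be $(\iota_1(\pi),\sigma)$ or $(\sigma,\iota_1(\pi))$, and let $(U,U')$ be the corresponding spaces. Let $\rho_1,\dots,\rho_t$ be unitary cuspidal, of total rank $d$. Take the Bessel coefficient of $E(f,s)$ which is a function on $[\OO(U')]$. Its depth is $d$ in the first case and $d-1$ in the second. For a suitable $S$, a holomorphic section $f$ and $\varphi'\in\kappa'$, its pairing with $\varphi'$ equals
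\begin{multline*}
\prod_i\frac{L^S(s_i+\hf,\rho_i\times\kappa')}{L^S(s_i+1,\rho_i\times\kappa)L^S(2s_i+1,\rho_i,r_U)}\\
\times\prod_{i<j}\frac1{L^S(1+s_i-s_j,\rho_i\times\rho_j^\vee)L^S(1+s_i+s_j,\rho_i\times\rho_j)} .
\end{multline*}
\end{prop}

\begin{prop}\label{choose}
There is a pure irreducible $\sigma\subset\cA_0(W)$ with nonzero period against $\iota_1(\pi)$.
\end{prop}
\begin{proof}
We choose vectors of $\pi$ at two places $v_1,v_2$, where all data are unramified. The first makes the restriction to $\OO(W)$ cuspidal, and the second produces a pure constituent.

\emph{The place $v_1$.} By Chebotarev's theorem, choose $v_1$ with a large residue field $\mathfrak f$, such that $V$ and $W$ split, and Frobenius acts trivially on a reduction modulo $\ell$ of the lift of $\pi$. Then $-1$ is not a Satake eigenvalue, so the Satake parameter has connected centralizer. By Kato's criterion \cite{K}, the corresponding unitary unramified principal series of $\SO(V)(F_{v_1})$ is irreducible. So it is contained in $\pi_{v_1}$.

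We find a nilpotent $Y\in\mathfrak{so}(V)(\mathfrak f)$ whose projection $X$ to $\mathfrak{so}(W)$ stabilizes no nonzero isotropic subspace. Suppose first that $\dim W$ is even. Identify $W(\mathfrak f)$ with a product $L$ of two finite fields, each with a nontrivial involution, with the form $\mathrm{Tr}(\mu y\bar y')$. Let $X=-\bar X$ generate $L$, with characteristic polynomial $P$. For $y\in L$, define $Y$ by $Yy'=Xy'+\la y',y\ra e$ and $Ye=-\la e,e\ra y$. Then
\[
\det(s-Y)=P(s)\Big(s+\la e,e\ra\,\mathrm{Tr}\frac{\mu y\bar y}{s-X}\Big).
\]
By partial fractions, this is a power of $s$ exactly when $y\bar y$ equals a certain element of $L$ fixed by the involution. Norms of finite fields are surjective, so such a $y$ exists. If $\dim W$ is odd, do the same on a non-split hyperplane of $W(\mathfrak f)$, with $L$ a field, and extend by zero.

The element $Y$ defines a character of the first congruence subgroup $K_1$ of $\SO(V)(F_{v_1})$. It is trivial on the intersection with a Borel subgroup, as $Y$ is nilpotent. So the principal series has a $K_1$-eigenvector with this character. On $K_1\cap\SO(W)$ the character is given by $X$. It is therefore nontrivial on the unipotent radical of every proper parabolic subgroup of $\SO(W)(F_{v_1})$. Hence a function on $[\OO(W)]$ transforming by it is cuspidal.

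\emph{The place $v_2$.} Let $\tau$ be the lift of $\pi$. Let $T$ be the spherical Hecke operator of $\OO(W)(F_{v_2})$ whose eigenvalue on $\sigma_{v_2}$ is $L(\hf,\tau_{v_2}\times\sigma_{v_2})^{-1}$. It vanishes on no tempered representation. The restriction of the tempered representation $\pi_{v_2}$ to $\OO(W)(F_{v_2})$ is tempered. So $T$ does not kill the spherical vector of $\pi_{v_2}$.

Take a pure tensor $\varphi\in\iota_1(\pi)$ with the above eigenvector at $v_1$ and the spherical vector at $v_2$. Then $T\varphi\ne0$. By weak approximation for $\SO(V)$ at $\{v_1,v_2\}$, after translating $\varphi$ at the other places, $T\varphi$ has nonzero restriction to $\OO(W)(\BA)$. The restriction of $\varphi$ is a cusp form. So it has an irreducible constituent $\sigma$, spherical at $v_2$, on which $T\neq0$.

Suppose that $\sigma$ is not pure. Let $\rho|\cdot|^x$ be a summand of its lift, with $x>0$ maximal. By Prop.~\ref{RS} and (L), the Eisenstein series induced from $\rho|\cdot|^s\otimes\pi$ has a pole at $s=\hf+x$. By Prop.~\ref{expo}, so does $c^S(s;\rho,\pi)$. By (L), $x=\hf$ and $\rho$ is a summand of $\tau$. But then $T$ vanishes on $\sigma$, a contradiction.
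\end{proof}

Fix such a $\sigma$. By induction $m(\sigma)=1$. Let $\tau=\boxplus_{i=1}^r\tau_i$ and $\eta=\boxplus_j\eta_j$ be the lifts of $\pi$ and $\sigma$, of ranks $k$ and $a$. Put $n=\hf(k+a)$. Thus
\[
(a,k-1)=(n,n-1)\ \text{ if $\dim V$ is odd},\qquad (a,k-1)=(n-1,n)\ \text{ if it is even}.
\]
By Lemma \ref{disc}, the $\tau_i$ and the $\eta_j$ have opposite types, so they are all distinct. Prop.~\ref{RS} gives a pole at $s=\hf$ of the Eisenstein series induced from $\eta_j|\cdot|^s\otimes\pi$. By Prop.~\ref{expo}, $c^S(s;\eta_j,\pi)$ has a pole there, so that
\begin{equation}\label{central}
L^S(\hf,\tau_i\times\eta_j)\ne0\qquad\text{for all }i,j .
\end{equation}

Put $\bW=W\oplus\BH^k$ and $\bV=V\oplus\BH^{k+a}$. By \eqref{central}, Prop.~\ref{res} applies to three sets of data.
\begin{itemize}
\item The $\tau_i|\cdot|$, the $\eta_j|\cdot|^{1/2}$ and $\pi$ give an irreducible representation $\cE$ of $\OO(\bV)(\BA)$. It has realizations $R_\iota$, depending linearly on $\iota\in\cM(\pi)$.
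\item The $\eta_j|\cdot|^{1/2}$ and $\iota(\pi)$ give a residual representation $\cE'_\iota$ on $\OO(V\oplus\BH^a)$.
\item The $\tau_i|\cdot|^{1/2}$ and $\sigma$ give an irreducible representation $J$ of $\OO(\bW)(\BA)$, with a realization $R_\sigma$.
\end{itemize}

Write $\bV=\BH^a\oplus Fe\oplus\bW$, with a chain $x_1,\dots,x_a$ in $\BH^a$. Write $\bW=\BH^{k-1}\oplus Fe'\oplus V'$, with a chain $y_1,\dots,y_{k-1}$ in $\BH^{k-1}$. Here $Q(e')=-Q(e)$ and $W\subset V'$. We identify $V'$ with $V$ by an isometry fixing $W$. The two descents are
\[
\cD\xi=\xi[x_1,\dots,x_a;e],\qquad \cB\phi=\phi[y_1,\dots,y_{k-1};e'] .
\]
They are functions on $[\OO(\bW)]$ and on $[\OO(V')]$. We also write $\cD$ for the same coefficient on smaller groups. Taking residues in the two cases of Prop.~\ref{RS}, we obtain
\begin{equation}\label{seed}
\cD\cE'_{\iota_1}\not\perp\sigma,\qquad \cB R_\sigma(J)\not\perp\iota_1(\pi).
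\end{equation}

\section{The first descent and its constant terms}

Let $0=E_0\subset E_1\subset\dots\subset E_j$ be an isotropic flag in $\bV$, and let $N$ be the unipotent radical of its stabilizer $P$. Consider linear maps
\[
f_i:E_i/E_{i-1}\to E_{i+1}/E_i\quad(1\le i\le j),\qquad E_{j+1}=E_j^\perp .
\]
After splitting the flag, they define $A_f\in\mathfrak{so}(\bV)$ of degree $-1$, and a character $\psi_f(g)=\psi(-\hf\tr(A_fg))$ of $[N]$. The character in \eqref{coef} corresponds to $x_i\mapsto x_{i+1}$.

\begin{lem}\label{van}
Suppose that the image of $f_j\cdots f_1$ contains an anisotropic vector $u$. Then the $(N,\psi_f)$-coefficient vanishes on $R_\iota(\cE)$ if $j>a$. It also vanishes if $j=a$, $\dim V$ is odd and $Q(u)\notin Q(e)F^{\times2}$.
\end{lem}
\begin{proof}
Choose an unramified place $v$ where $V$ and $W$ split. In the second case, require also that $Q(u)/Q(e)$ is not a square at $v$. This is possible since $W$ then has trivial discriminant. The Satake parameters of $\tau_v$ and $\eta_v$ consist of pairs $\alpha,\alpha^{-1}$. So the constituents of $\cE_v$ on $\SO(\bV)(F_v)$ are subquotients of representations induced from a character of a parabolic subgroup with Levi part $\GL_3^{k/2}\times\GL_2^{a/2}$.

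If the coefficient is nonzero, then by Mackey theory \cite[\S6]{BZ}, $\psi_f$ is trivial on $N\cap P'$ for some parabolic subgroup $P'$ of this type. By the Cayley transform, $A_f$ is orthogonal to $\mathfrak n\cap\mathfrak p'$ for the trace form. So there is an $A$ in the nilradical of $\mathfrak p'$ with $A\equiv A_f$ modulo $\mathfrak p$. Then $A^j\bV$ meets $u+E_j$, so it contains a vector of norm $Q(u)$.

On the other hand, $P'$ stabilizes a flag of $n$ isotropic subspaces, whose last term $E'$ is maximal isotropic. Hence $A^n\bV\subset E'^\perp$ and $A^{n+1}\bV\subset E'$. If $\dim V$ is even, then $E'^\perp=E'$ and $n=a+1$. If $\dim V$ is odd, then $n=a$, and the norms of vectors in $E'^\perp$ lie in $Q(e)F_v^2$. In each case we have a contradiction.
\end{proof}

All our root exchanges take place among the following groups. Let $c_1,\dots,c_p$, $d_1,\dots,d_{p'}$ be a basis of an isotropic subspace $X$, and let $U$ be the orthogonal complement of $X\oplus X^*$. Fix $u,u'\in U(F)$ with $u\ne0$, and $u^*\in U(F)$ with $\la u,u^*\ra=1$. For basis vectors $b,b'$, put
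\[
(b\lt b')=\n_b(Fb'^*),\qquad (d_j\lt c_{p+1})=\n_{d_j}(Fu^*).
\]
Let $\nu:\{1,\dots,p'\}\to\{0,\dots,p\}$ satisfy $\nu(j+1)-\nu(j)\in\{0,1\}$ and $\nu(p')\ge p-1$. Let $\cU_\nu$ be generated by
\begin{gather*}
\n_b(X),\quad \n_{c_i}(U),\quad \n_{d_j}(U\cap u^\perp),\quad (c_i\lt c_{i'}),\ (d_j\lt d_{j'})\quad(i<i',\ j<j'),\\
(c_i\lt d_j)\quad(i\le\nu(j)),\qquad (d_j\lt c_i)\quad(\nu(j)+2\le i\le p+1).
\end{gather*}
Define a character by
\begin{equation}\label{char}
\n_{c_i}(y)\mapsto\psi(\la y,c_{i+1}\ra),\quad \n_{d_j}(y)\mapsto\psi(\la y,d_{j+1}\ra),\qquad c_{p+1}=u,\ d_{p'+1}=u' .
\end{equation}
This rule could be nontrivial only on the commutators of the following pairs: $(c_i\lt d_j)$ with $(d_j\lt c_{i+1})$; $(d_j\lt c_i)$ with $(c_i\lt d_{j+1})$; and $(d_{p'}\lt c_i)$ with $\n_{c_i}(U)$. The conditions on $\nu$ exclude all three, so it is a character.

For $\nu\equiv p$, the coefficient is $\xi[c_1,\dots,c_p;u]$, followed by the coefficient $[d_1,\dots,d_{p'};u']$ taken inside the stabilizer of $u$. Denote it by $\cC_{u,u'}$.

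\begin{lem}\label{chains}
As functions on the subgroup of $\OO(U)$ fixing $u$ and $u'$, all the $\cU_\nu$-coefficients are $\sim\cC_{u,u'}$.
\end{lem}
\begin{proof}
If $\nu\not\equiv p$, let $j$ be the largest index with $\nu(j)=\nu(1)$, and raise $\nu(j)$ by one, to $i$ say. The conditions on $\nu$ are preserved. The effect is to replace $(d_j\lt c_{i+1})$ by $(c_i\lt d_j)$. The character pairs these two groups perfectly, so Lemma \ref{exch} applies.
\end{proof}

For an isotropic subspace $Y$, denote by $\xi_Y$ the normalized constant term along the unipotent radical of its stabilizer.

\begin{prop}\label{tower}
Let $Y\subset\bW$ be isotropic. As $\xi$ runs over $R_\iota(\cE)$, the functions $(\cD\xi)_Y$ and the functions $|\det|_Y^{1/2}\,\cD(\xi_Y)$ have the same space of restrictions to the Levi subgroup $\GL(Y)\times\OO(Y^\perp\cap\bW/Y)$.
\end{prop}
\begin{proof}
Take $c_i=x_i$ and $u=e$, and let the $d_j$ be a basis of $Y$. Omit the groups $(d_j\lt d_{j'})$, and make the character trivial on all the $\n_{d_j}$. Then every constant $\nu\equiv i$, $0\le i\le a$, gives a group $\cU_i$ with a character. The $\cU_a$-coefficient is the constant term of $\cD\xi$.

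Lemma \ref{exch} exchanges $\prod_j(x_i\lt d_j)$ with $\prod_j(d_j\lt x_{i+1})$. So it passes from $\cU_i$ to $\cU_{i-1}$, with $\delta=|\det|_Y^{-1}$. The group $\cU_0$ is the unipotent radical attached to the flag $Y\subset Y+Fx_1\subset\cdots$, with only $\prod_j(d_j\lt x_1)$ missing. Expand along this missing group. The nontrivial characters contribute zero by Lemma \ref{van}, with $j=a+1$. The trivial character gives $\cD$ of the constant term of $\xi$.

Finally, the square roots of the modulus characters for $\bV$ and for $\bW$ have ratio $|\det|_Y^{a+1/2}$. Together with $|\det|_Y^{-a}$, this gives the exponent $\hf$.
\end{proof}

Put $\Sigma_\iota=\cD R_\iota(\cE)$. By Props.~\ref{tower} and \ref{res}(1), the constant terms of its elements are finite under the centers of the Levi subgroups. So $\Sigma_\iota$ consists of automorphic forms \cite[I.3]{MW}. Their cuspidal data on the general linear factors are among the $\tau_i|\cdot|^{-1/2}$ and the $\eta_j$, without repetition.

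Decompose $\Sigma_\iota$ into generalized eigenspaces of the Hecke algebras at almost all places. Let $\Sigma_\iota^\flat$ be the direct summand corresponding to $J$, that is, to
\[
\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}\boxplus\eta .
\]
Let $\mathfrak t$ be the irreducible space of unitary Eisenstein series on $\GL_k$ induced from the $\tau_i$. For an automorphic form $\phi$ on $\OO(\bW)$, define $\mathbf c(\phi)$ in three steps. Take the constant term on $\GL_k\times\OO(W)$. Keep the component with cuspidal support $\tau_1|\cdot|^{-1/2},\dots,\tau_r|\cdot|^{-1/2}$ on $\GL_k$. Then project to cusp forms on $\OO(W)$.

\begin{cor}\label{flat}
\begin{enumerate}
\item The cuspidal data of $\Sigma_\iota^\flat$ have the form $((\tau_i|\cdot|^{-1/2})_{i\in I};\kappa)$, for ordered subsets $I$. In particular $\Sigma_\iota^\flat$ is square integrable, and hence semisimple.
\item $\mathbf c$ maps $\Sigma_\iota$ and $R_\sigma(J)$ into $\Ind(\mathfrak t|\cdot|^{-1/2}\otimes\cA_0(W))$.
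\item $\Sigma^\flat_{\iota_1}$ contains a copy of $J$.
\end{enumerate}
\end{cor}
\begin{proof}
If $\eta_j$ occurred on a general linear factor, it would occur twice in the isobaric sum above, by the existence and uniqueness of lifts. It occurs once, which proves (1). Part (2) follows from Props.~\ref{tower} and \ref{res}(2),(3). By the same propositions and \eqref{seed}, $\mathbf c$ induces a nonzero map $\Sigma_{\iota_1}\to\Ind(\mathfrak t|\cdot|^{-1/2}\otimes\sigma)$. It factors through the semisimple module $\Sigma_{\iota_1}^\flat$. Its image is therefore the unique irreducible subrepresentation $J$.
\end{proof}

\section{Fourier expansions I}

Let $\iota,\iota'\in\cM(\pi)$ be nonzero. Let $\Lambda$ be a coefficient whose values are functions on $[\OO(V')]$. We say that $\Lambda$ is \emph{null for $(\iota,\iota')$} if $\Lambda(R_\iota\cE)\perp\iota'(\pi)$. The relation $\sim$, with $L=\OO(V')$, preserves this property. This section and the next prove

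\begin{prop}\label{orth}
If $\iota\perp\iota'$, then $\cB\cD$ is null for $(\iota,\iota')$.
\end{prop}

Let $U_0$ be the hyperbolic plane spanned by $e$ and $e'$. Of the two chains $x$ and $y$, call the longer one $c_1,\dots,c_n$, and the shorter one $d_1,\dots,d_{n-1}$. Then $U=U_0\oplus V'$ in the notation of Sec.~4. We consider $\cC_{u,u'}$ for bases $u,u'$ of $U_0$.

\begin{lem}\label{iso}
If $u$ is isotropic, then $\cC_{u,u'}$ is null for $(\iota,\iota')$ if and only if $\iota\perp\iota'$.
\end{lem}
\begin{proof}
Let $D_j$ be the span of $d_1,\dots,d_j$. Let $N_j$ be the unipotent radical of the flag $D_1\subset\dots\subset D_j$ in $\OO(D_j\oplus V'\oplus D_j^*)$, with the character $\theta$ of $[d_1,\dots,d_j;0]$. For $0\le j\le n-1$, let $\gamma_j$ and $z_j$ be the chain and the last vector of the list
\[
c_1,\dots,c_n,\ u,\ d^*_{n-1},\dots,d^*_{j+1}.
\]
Thus $z_{n-1}=u$, and $z_j=d^*_{j+1}$ for $j<n-1$. For $\xi\in R_\iota(\cE)$, put
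\[
\cR_j(\xi)(g)=\int_{[N_j]}\int_{[D_j]}\xi[\gamma_j;z_j](\n_{z_j}(y)hg)\,\psi^{-1}(\la y,d_j^*\ra)\,\theta^{-1}(h)\,dy\,dh .
\]
Since $\n_{d_i}(u)=\n_u(-d_i)$ and $\la u,u'\ra\neq0$, we have $\cR_{n-1}=\cC_{u,u'}$ up to rescaling.

Let $j\ge1$, and apply \eqref{expand}. The integral over $[D_j]$ keeps the vectors $z'\in d_j^*+V'+D_j$. The anisotropic ones contribute zero by Lemma \ref{van}. The isotropic ones are the vectors $\n_{d_j}(b)d_j^*$, for $b\in V'\oplus D_{j-1}$. The stabilizer of $d_j^*$ in $N_j$ is $\n_{d_j^*}(D_{j-1})\rtimes N_{j-1}$. Unfolding, and changing the sign of $d_{j-1}^*$, we get
\[
\cR_j(\xi)(g)=\int_{(V'\oplus D_{j-1})(\BA)}\cR_{j-1}(\xi)(g\,\n_{d_j}(b))\,db,\qquad g\in\OO(V')(\BA).
\]
Averaging $\xi$ along $\n_{z_j}$ against a test function $\alpha$ multiplies the integrand by $\widehat\alpha(\n_{d_j}(-b)d_j^*)$. So the integrand has compact support, independent of $g$, and it can be localized at $b=0$. Thus $\cR_j\sim\cR_{j-1}$.

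Finally, by \eqref{expand},
\[
\cR_0(\xi)=\sum_{z'\in V'(F)}\xi[c_1,\dots,c_n,u,d^*_{n-1},\dots,d_1^*;z'],
\]
where the chain has length $2n=k+a$. The anisotropic $z'$ contribute zero. For $z'\ne0$ isotropic, keep applying \eqref{expand}. We end with Bessel coefficients of larger depth, and with constant terms along isotropic subspaces of dimension more than $k+a$. All of these vanish, the latter by Prop.~\ref{res}(1). Only $z'=0$ remains. By Witt's theorem and Prop.~\ref{res}(2), the values of this term fill $\iota(\pi)$.
\end{proof}

Next we interlace the two chains. Put $d_n=u'$, and choose $d_n^*\in U_0$ with $\la d_n,d_n^*\ra=1$. With $b$ running over $c_1,\dots,c_n,d_1,\dots,d_{n-1}$, let $\cN$ be generated by
\begin{gather*}
\n_b(X),\qquad \n_b(U)\quad(b\ne c_n),\qquad \n_{c_n}(U\cap u'^\perp),\\
(c_i\lt c_j),\ (d_i\lt c_j)\quad(i<j\le n),\qquad (c_i\lt d_j),\ (d_i\lt d_j)\quad(i<j<n).
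\end{gather*}
Give it the character \eqref{char}, which here depends only on $u$ modulo $u'$. Let $Z$ be the group of the elements
\[
z(\lambda)=\prod_{j=1}^n\n_{c_j}(\lambda d_j^*).
\]
Each sends $d_j$ to $d_j-\lambda c_j$ for all $j$. So $Z$ normalizes $\cN$ and fixes its character. Extend the character to $\cN Z$ by $z(\lambda)\mapsto\psi(\lambda\la d_n^*,u\ra)$, and denote the coefficient by $\cN_{u,u'}$.

\begin{lem}\label{inter}
$\cC_{u,u'}\sim\cN_{u,u'}$.
\end{lem}
\begin{proof}
By Lemma \ref{chains} we may replace $\cC_{u,u'}$ by the $\cU_\nu$-coefficient with $\nu(j)=j$. Modulo $\cU_\nu\cap\cN Z$, the group $\cU_\nu$ is $\big(\prod_{j\le n}\n_{c_j}(Fd_j^*)\big)/Z$, and the group $\cN Z$ is $\prod_{j<n}(d_j\lt c_{j+1})$. In coordinates $(\lambda_j)$ and $(\mu_j)$, the commutator pairing is $\psi\big(\pm\sum_{j<n}\mu_j(\lambda_j-\lambda_{j+1})\big)$. It is perfect, so Lemma \ref{exch} applies.
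\end{proof}

\begin{proof}[Proof of Prop.~\ref{orth} for $\dim V$ even]
Here $c=y$ and $d=x$. The coefficient $\cB\cD$ is the coefficient $\cC_{e,e'}$ of Sec.~4 for the two chains in the opposite order, $x$ first. Apply Lemma \ref{chains} in that order, with $\nu(j)=j-1$. The resulting group and character are $\cN$ and its character, for $u'=e$ and $u=e'$. Expanding along $Z$, and using Lemma \ref{inter}, we get
\[
\cB\cD\sim\sum_{\lambda\in F}\cN_{e'+\lambda e,\,e},\qquad \cN_{e'+\lambda e,\,e}\sim\cC_{e'+\lambda e,\,e}.
\]
If $\lambda\ne\pm1$, then $e'+\lambda e$ is anisotropic. The term then vanishes by Lemma \ref{van}, since $n=a+1$. The two remaining terms are null by Lemma \ref{iso}.
\end{proof}

\section{Fourier expansions II}

When $\dim V$ is odd, the analogous sum over $\lambda$ is the Fourier expansion of a function on the metaplectic group, and $\cB\cD$ is one of its nonconstant terms. We need a version of the description of distinguished representations by Gelbart and Piatetski-Shapiro \cite{GPS}.

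For $t_0\in F^\times$, let $\omega^+=\otimes\omega_v^+$ be the even Weil representation of $\Mp_2(\BA)$ attached to the form $t_0x^2$. We recall the following local fact (see \cite{Ge,GPS}). A genuine principal series of $\Mp_2(F_v)$ has a one dimensional $\psi(t\,\cdot)$-Whittaker quotient for each $t\ne0$. It is irreducible, unless its constituents are an even Weil representation and a special representation. The former has Whittaker functionals for one square class of $t$, and the latter for the other three. Hence:
\begin{itemize}
\item[($*$)] An irreducible genuine representation which is not supercuspidal, and has Whittaker functionals only for $t\in t_0F_v^{\times2}$, is $\omega_v^+$.
\end{itemize}

\begin{lem}\label{mp}
Let $\cT,\cT'$ be translation invariant spaces of genuine functions on $\SL_2(F)\backslash\Mp_2(\BA)$. Assume that the center of each $\Mp_2(F_v)$ acts on both by the same character. Assume that the Fourier coefficients of index $t\notin t_0F^{2}$ vanish on both. If the constant term is nonzero on $\cT$ and zero on $\cT'$, then $\cT'=0$.
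\end{lem}
\begin{proof}
Fix $v$, and let $\alpha$ be a test function on the upper unipotent subgroup at $v$, with $\widehat\alpha=0$ on $t_0F_v^{2}$. For $\Phi$ in either space, the Fourier expansion shows that $\alpha*\Phi$ vanishes on the elements which are trivial at $v$. By weak approximation $\alpha*\Phi=0$. So every subquotient at $v$ has Whittaker functionals only for $t\in t_0F_v^{\times2}$. The space $\cT$ has a nonzero Jacquet module at $v$. By ($*$) it has $\omega_v^+$ as a subquotient. So the common central character is that of $\omega_v^+$, at every $v$.

Suppose that $\Theta\subset\cT'$ is irreducible. By ($*$), $\Theta_v\cong\omega_v^+$ at all places outside a finite set $S$. Take $\Phi\in\Theta$, spherical outside $S$, whose $t_0$-coefficient $W_\Phi$ is nonzero at $1$. Take an even theta series $\theta_\phi$, and the Eisenstein series $E(f,s)$ on $\SL_2$ whose pole at $s=1$ has constant residue. Since only one square class occurs, $\int\Phi\,\overline{\theta_\phi}\,E(f,s)$ unfolds to the integral of $W_\Phi\overline{W_{\theta_\phi}}f$. Outside $S$ this gives $\zeta^S(s)$. At $v\in S$, take $\phi_v$ even and supported near $\pm1$, and $f_v$ supported near the Borel subgroup. The contributions of $1$ and $-1$ agree, since the central characters do. So the integral at $S$ is a nonzero constant.

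The pole at $s=1$ now shows that $\la\Phi,\theta_\phi\ra\ne0$. Hence $\Theta\cong\omega^+$. The $t_0$-Whittaker functional of $\omega^+$ is unique. So a multiple of the embedding of $\omega^+$ as $\Theta$ differs from $\phi\mapsto\theta_\phi$ only by constant terms. A genuine automorphic function equal to its constant term is invariant under both adelic unipotent subgroups, hence is zero. Thus every $\theta_\phi$ is cuspidal, which is false.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{orth} for $\dim V$ odd]
Here $c=x$ and $d=y$. Put $t_0=Q(e)$, and choose isotropic $d_n,d_n^*\in U_0$ with $\la d_n,d_n^*\ra=1$ and $e=d_n^*+t_0d_n$. For $t\in F$ put $u_t=d_n^*+t\,d_n$, so that $Q(u_t)=t$. Write $\cC_t=\cC_{u_t,d_n}$. Since $d_n$ is a nonzero multiple of $e'$ modulo $e$, we have $\cC_{t_0}=\cB\cD$ up to rescaling. By Lemma \ref{van}, $\cC_t=0$ on $R_\iota(\cE)$ for $t\notin t_0F^2$. Lemma \ref{iso} applies to $\cC_0$.

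The group $\mathbf N=\cN\cdot\n_{d_n}(V')$ is the unipotent radical of the flag of subspaces spanned by $c_1,d_1,\dots,c_i,d_i$, for $i\le n$. Let $\SL_2$ act simultaneously on the $n$ planes $Fc_i+Fd_i$. Its upper unipotent subgroup is $Z$. Let $\mathbf N_0\subset\cN$ be obtained by omitting $\n_{c_n}(V')$. The character \eqref{char} of $\mathbf N_0$ is independent of $t$. It is fixed by $\mathbf N$, $\SL_2$ and $\OO(V')$, and it is nontrivial on $\n_{c_n}(Fd_n)$. It therefore defines a quotient of $\mathbf N$, which is the Heisenberg group of $F^2\otimes V'$.

Let $\theta_\phi$, for $\phi$ a Schwartz function on $V'(\BA)$, be the theta series on $\mathbf N\rtimes(\Mp_2\times\OO(V'))$ with this central character. For $\xi\in R_\iota(\cE)$ and $\varphi'\in\iota'(\pi)$, put
\[
\Phi(g)=\int_{[\OO(V')]}\int_{[\mathbf N]}\xi(ygh)\,\overline{\theta_\phi(ygh)}\,\overline{\varphi'(h)}\,dy\,dh .
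\]
These functions span a translation invariant space $\cT_{\iota,\iota'}$. It is genuine because $\dim V'$ is odd. Unfolding $\theta_\phi$, we find that the Fourier coefficient of $\Phi$ of index $t$, at $1$, is
\[
\int_{V'(\BA)}\big\la\cN_{u_t,d_n}(\n_{d_n}(b)\xi),\varphi'\big\ra\,\overline{\phi(b)}\,db .
\]
By Lemma \ref{inter}, this coefficient vanishes on $\cT_{\iota,\iota'}$ if and only if $\cC_t$ is null for $(\iota,\iota')$.

The element $(-1,-1)\in\SL_2\times\OO(V')$ is the central element $-1$ of $\OO(\bV)$. At each place its lifts act by scalars in the Weil representation. So the local central characters of $\cT_{\iota,\iota'}$ are determined by those of $\cE$ and $\pi$, and do not depend on $(\iota,\iota')$. By Lemma \ref{iso}, the constant term is nonzero on $\cT_{\iota,\iota}$, and is zero on $\cT_{\iota,\iota'}$ for $\iota\perp\iota'$. Lemma \ref{mp} gives $\cT_{\iota,\iota'}=0$. In particular $\cC_{t_0}$ is null.
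\end{proof}

\section{The conclusion of the proof}

For an admissible representation $\Pi$ of $\OO(\bW)(\BA)$, the operator $M(s;\tau_i,\Pi)$ on $\Ind(\tau_i|\cdot|^s\otimes\Pi)$ is defined for $\Re\,s$ large by the usual integral. It is functorial in $\Pi$. So for $\Pi=J$, its meromorphic continuation can be computed from any embedding of $J$ in a representation induced from cuspidal data.

\begin{prop}\label{rigid}
Every subrepresentation of $\Sigma_\iota^\flat$ isomorphic to $J$ equals $R_\sigma(J)$, as a space of functions.
\end{prop}
\begin{proof}
We first show that $M(s;\tau_i,J)$ has a pole of order at least two at $s=\hf$, for each $i$. Consider
\[
\Ind(\tau_i|\cdot|^s\times\tau_1|\cdot|^{z_1}\times\dots\times\tau_r|\cdot|^{z_r}\otimes\sigma).
\]
By (E3), (L) and \eqref{central}, the scalar factor of $M(w_*)$ near the point $s=z_j=\hf$ is a unit times
\[
(s-\hf)^{-1}(s+z_i-1)^{-1}\prod_j(z_j-\hf)^{-1}.
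\]
So the residue of $M(w_*)$ at $z_1=\dots=z_r=\hf$ has a pole of order at least two at $s=\hf$. Let $w$ first act as $w_*$ on the variables $z$, and then change the sign of $s$. It differs from $w_*$ by a permutation, whose operator is holomorphic and invertible at our point, by (E2). So the residue of $M(w)$ has the same pole. This residue is the composition of a surjection onto $\Ind(\tau_i|\cdot|^s\otimes J)$, given by Prop.~\ref{res}(1), with $M(s;\tau_i,J)$. The claim follows.

Now let $j:J\to\Sigma_\iota^\flat$ be an embedding. Suppose that $J$ embeds in $\Ind(\mathfrak t|\cdot|^{-1/2}\otimes\kappa)$, with $\kappa\subset\cA_0(W)$ irreducible. Then $\kappa$ has lift $\eta$, so it is pure. By the remarks after Prop.~\ref{expo}, $\kappa\cong\sigma$, and the embedding is unique up to a scalar. Since $m(\sigma)=1$, the space
\[
\Hom\big(J,\Ind(\mathfrak t|\cdot|^{-1/2}\otimes\cA_0(W))\big)
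\]
is one dimensional. It contains $\mathbf c\circ j$, and the nonzero element $\mathbf c\circ R_\sigma$. So $\mathbf c\circ j'=0$ for some $j'=j-\lambda R_\sigma$.

Suppose that $j'\ne0$. Then it has a nonzero cuspidal constant term, possibly along the whole group. By Cor.~\ref{flat}(1), this embeds $J$ in
\[
\Ind\big(\times_{h\in I}\tau_h|\cdot|^{-1/2}\otimes\kappa\big),
\]
with $\kappa$ cuspidal. Since $\mathbf c\circ j'=0$, the set $I$ omits some index $i$. Then $M(s;\tau_i,J)$ is the restriction of a product of $M(s;\tau_i,\kappa)$ and the operators $M(s\pm\hf;\tau_i,\tau_h)$, $h\in I$. By (E2), the first has at most a simple pole at $s=\hf$, and the others are holomorphic there. This contradicts the claim. So $j=\lambda R_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Cor.~\ref{flat}(1), $\Sigma_\iota$ is the direct sum of its $J$-isotypic part and a module with no subquotient $J$. By Prop.~\ref{rigid}, the projection of $\cD R_\iota$ to the first summand has the form $R_\sigma\circ\cL_\iota$, where
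\[
\cL_\iota\in\Hom_{\OO(\bW)(\BA)}(\cE,J)
\]
is linear in $\iota$.

Fix $\xi\in\cE$. The forms $\cD R_\iota\xi$, for $\iota\in\cM(\pi)$, generate an admissible module. So there is one element $h$ of the Hecke algebra of $\OO(\bW)(\BA)$ with
$R_\sigma\cL_\iota\xi=\cD R_\iota(h\xi)$ for all $\iota$. Let $\varphi\in\pi$. By Prop.~\ref{orth}, the sesquilinear form $(\iota,\iota')\mapsto\la\cB R_\sigma\cL_\iota\xi,\iota'\varphi\ra$ vanishes on orthogonal pairs. Hence
\begin{equation}\label{key}
\la\cB R_\sigma\cL_\iota\xi,\ \iota'\varphi\ra=\la\iota,\iota'\ra\,\beta(\xi,\varphi),
\end{equation}
with $\beta$ independent of $\iota$ and $\iota'$. By Cor.~\ref{flat}(3), $\cL_{\iota_1}$ is surjective. So $\beta\ne0$, by \eqref{seed}.

Let $\cE_0$ be the set of $\xi$ with $\beta(g\xi,\varphi)=0$ for all $g\in\OO(\bW)(\BA)$ and all $\varphi$. It is a proper $\OO(\bW)(\BA)$-submodule of $\cE$. For $\iota\ne0$, \eqref{key} gives $\ker\cL_\iota\subset\cE_0$. Since $J$ is irreducible, $\cL_\iota\ne0$ and $\ker\cL_\iota=\cE_0$. By Schur's lemma all the $\cL_\iota$ lie on one line. The linear map $\iota\mapsto\cL_\iota$ is injective, so $\dim\cM(\pi)=1$.
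\end{proof}

\begin{proof}[Proof of Corollary \ref{corSO}]
For $\dim V$ odd, $\OO(V)=\SO(V)\times\{\pm1\}$. Let $\dim V$ be even, and let $\pi$ be an irreducible representation of $\OO(V)(\BA)$ whose restriction contains $\pi_0$. Fix a place $v$. The cusp forms on $\SO(V)(F)\backslash\OO(V)(\BA)$ form the space $\cA_0(V)\oplus\det_v\cdot\cA_0(V)$. By Frobenius reciprocity, the space of $\SO(V)(\BA)$-maps from $\pi$ to the cusp forms on $\SO(V)$ has dimension $m(\pi)+m(\pi\otimes\det_v)\le2$. The restriction of $\pi$ is semisimple, and contains both $\pi_0$ and its conjugate. These two have the same multiplicity, and the corollary follows.
\end{proof}

\section{The Rankin--Selberg integrals and the computation at unramified places}

It remains to prove Prop.~\ref{RS}. Let $x_1,\dots,x_d$ be a chain in $\BH^d$. We induce from the stabilizer $P$ of the span of the $x_i^*$ in $\OO(U\oplus\BH^d)$, starting with an Eisenstein series on $\GL_d$. Let $R$ be the semidirect product of $\OO(U')$ with the unipotent group of the Bessel coefficient, and let $\psi_R$ be its character. In the first case the coefficient is $[x_1,\dots,x_d;e]$. In the second it is $[x_1,\dots,x_{d-1};e']$, where $e',e''$ is an orthogonal basis of the last hyperbolic plane, $x_d^*$ is a multiple of $e'-e''$, and $U'=W\oplus Fe''\cong V$.

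By Witt's theorem, $PR$ is open, and its rational points are $P(F)R(F)$. The group $P\cap R$ is the product of $\OO(W)$ with a maximal unipotent subgroup of $\GL_d$, on which $\psi_R$ is generic. Take $f$ supported in $PR$ at the places of $S$. Then only this orbit contributes. For $\Re\,s_1\gg\dots\gg\Re\,s_t\gg0$, the pairing unfolds to
\begin{equation}\label{unf}
\int_{(P\cap R)(\BA)\backslash R(\BA)}\mathcal P\big(f^{\mathrm{Wh}}(g),g\varphi'\big)\,\psi_R^{-1}(g)\,dg .
\end{equation}
Here $f^{\mathrm{Wh}}$ is the Whittaker coefficient on $\GL_d$, the form $\varphi'$ is translated by the $\OO(U')$-component of $g$, and $\mathcal P$ is the period. At $S$, take $f$ with small support, and with its $\GL_d$-component supported in the open cell. The integral at $S$ is then a nonzero constant.

Now fix $v\notin S$, and write $F,\mathcal O,\varpi,q,\zeta$ for the local objects. Every space $U$ has a self-dual lattice $\Lambda$, compatible with all decompositions, with stabilizer $K$. Both have volume one. Put $|h|=[\Lambda:\Lambda\cap h\Lambda]$. On a spherical vector of a representation $\Pi$ of $\OO(U)$, with $\dim U=m$, the function $|h|^{-\lambda}$ acts for $\Re\,\lambda$ large by
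\begin{equation}\label{doub}
Z_U(\lambda,\Pi)=L(\lambda-\tfrac m2+1,\Pi)\prod_{0\le j<[m/2]}\zeta(2\lambda-2j)^{-1}.
\end{equation}
This is the unramified doubling integral of Piatetski-Shapiro and Rallis \cite[Prop.~3]{LR}. It is the Satake transform of an explicit function on Cartan double cosets. By Macdonald's formula, it does not depend on the characteristic.

\begin{lem}\label{volume}
Let $\Gamma$ be a Lagrangian subspace of a quadratic space with a self-dual lattice $\Lambda$. Let $x,x^*\in\Lambda$ be a hyperbolic pair with $x^*\in\Gamma$, and let $u\perp x,x^*$. Let $\|u\|$ be the norm of $u$ modulo $\Gamma$, with unit ball the image of $\Lambda$. Then
\[
\vol(\n_x(u)\Lambda\cap\Gamma)=\vol(\Lambda\cap\Gamma)\max(1,\|u\|)^{-2}.
\]
\end{lem}
\begin{proof}
If $u\in\Gamma$, then $\n_x(u)$ preserves $\Gamma$ and its measure. If $u\in\Lambda$, it preserves $\Lambda$. So we may assume that $u=\varpi^{-i}y^*$ with $i>0$, where $y\in\Gamma$ and $y^*$ belong to a hyperbolic basis of $\Lambda$ adapted to $\Gamma$. Then $\n_x(-u)(\alpha x^*+\beta y)$ lies in $\Lambda$ if and only if $\alpha,\beta\in\varpi^i\mathcal O$. The other basis vectors of $\Gamma$ are fixed.
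\end{proof}

For $h\in\OO(U)$, let $\|\cdot\|_h$ be the norm on $U$ with unit ball $\Lambda+h\Lambda$. This ball has volume $|h|$ and dual $\Lambda\cap h\Lambda$. So for a primitive $z\in\Lambda$,
\begin{equation}\label{FT}
\int_U\max(1,\|u\|_h)^{-2\lambda}\psi^{\pm1}(\la u,z\ra)\,du=\zeta(2\lambda)^{-1}|h|\cdot\mathbf 1(h^{-1}z\in\Lambda).
\end{equation}
Let $\tilde U=Fx\oplus U\oplus Fx^*$, with lattice $\tilde\Lambda$. Lemma \ref{volume}, for the graph of $h$ in $\tilde U\oplus(-\tilde U)$, gives
\begin{equation}\label{norm}
|\n_x(u)h|=|h|\max(1,\|u\|_h)^2 .
\end{equation}

Let $\Gamma_h\subset\tilde U\oplus(-U)$ be the sum of $Fx^*$ and the graph $\{(hy,y)\}$, with the measure given by the $x^*$-coordinate and $y$. For $g\in\OO(\tilde U)$, put
\[
\Phi(g,h)=\vol\big((g\tilde\Lambda\oplus\Lambda)\cap\Gamma_h\big)^\lambda,\qquad\lambda=s+\tfrac m2 .
\]
If $g$ multiplies $x^*$ by $t$ and induces $g_0$ on $U$, then $\Phi(g,h)=|t|^\lambda|g_0^{-1}h|^{-\lambda}$. Hence the spherical section of $\Ind(|\cdot|^s\otimes\Pi)$ with value $v_0$ at $1$ is
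\begin{equation}\label{sect}
f(g)=Z_U(\lambda,\Pi)^{-1}\int_{\OO(U)}\Phi(g,h)\Pi(h)v_0\,dh .
\end{equation}
By Lemma \ref{volume}, $\Phi(\n_x(u),h)=|h|^{-\lambda}\max(1,\|u\|_h)^{-2\lambda}$.

\begin{lem}\label{step}
Let $v_0,v_0'$ be spherical Hecke eigenvectors in representations $\Pi,\kappa'$ of $\OO(U),\OO(U')$. Let $B$ be a bilinear form on $\Pi\times\kappa'$, whose values on translates of $v_0,v_0'$ have moderate growth. Consider the following two situations.
\begin{enumerate}
\item $B$ is a Bessel functional for $[x_1,\dots,x_l;e]$ in $U$, with $l\ge0$ and $U'=e^\perp\cap U_l$. Let $z$ be the first vector of this list, and put
\[
\mathcal I=\int_UB(f(\n_x(u)),v_0')\,\psi^{-1}(\la u,z\ra)\,du .
\]
\item $U'=U\oplus Fe''$ and $\tilde U=U'\oplus Fe'$, as above, and $B$ is $\OO(U)$-invariant. Put
\[
\mathcal I=\int_{\OO(U)\backslash\OO(U')}B(f(g),\kappa'(g)v_0')\,dg .
\]
\end{enumerate}
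Let $\epsilon\in\{0,1\}$ be the parity of $m=\dim U$. In both situations, for $\Re\,s$ large,
\[
\mathcal I=\frac{L(s+\hf,\kappa')}{L(s+1,\Pi)\,\zeta(2s+1)^\epsilon}\,B(v_0,v_0').
\]
\end{lem}
\begin{proof}
(1) Put $b(h)=B(\Pi(h)v_0,v_0')$ and
\[
\mathcal J_U(\lambda)=\int_{\OO(U)}|h|^{-\lambda}\,\mathbf 1(h^{-1}z\in\Lambda)\,b(h)\,dh .
\]
By \eqref{sect} and \eqref{FT}, $\mathcal I=\zeta(2\lambda)^{-1}Z_U(\lambda,\Pi)^{-1}\mathcal J_U(\lambda-1)$.

If $l=0$, the condition $h^{-1}z\in\Lambda$ means that $h\in\OO(U')K$. So $\mathcal J_U(\lambda)=Z_{U'}(\lambda,\kappa')b(1)$.

In general, $b(h)\neq0$ implies $\|h^{-1}z\|\ge1$. For $l=0$ this holds since $Q(z)$ is a unit. For $l\ge1$, write $h\in\n_{x_1}(u)\,t\,h_1K$, where $t\in\GL_1$ scales $x_1$ and $h_1\in\OO(U_1)$. Let $z_1$ be the second vector of the list. The equivariance of $b$ forces $|t|\,\|h_1^{-1}z_1\|\le1$, and by induction $\|h_1^{-1}z_1\|\ge1$. So $\|h^{-1}z\|=|t|^{-1}\ge1$.

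Therefore only $|t|=1$ contributes to $\mathcal J_U$. By \eqref{norm} and \eqref{FT}, $\mathcal J_U(\lambda)=\zeta(2\lambda)^{-1}\mathcal J_{U_1}(\lambda-1)$. Altogether,
\[
\mathcal I=\frac{Z_{U'}(\lambda-l-1,\kappa')}{Z_U(\lambda,\Pi)}\prod_{j=0}^l\zeta(2\lambda-2j)^{-1}\,b(1).
\]
Now use \eqref{doub}, with $\dim U'=m-2l-1$.

(2) Insert \eqref{sect}, and use $\Phi(g,h)=\Phi(h^{-1}g,1)$ to combine the two integrals into one over $\OO(U')$. We have $\tilde U\oplus(-U)\cong U'\oplus(-U')$, and $\Gamma_1$ becomes the graph of the identity. So $\Phi(g,1)=|g|^{-\lambda}$ on $\OO(U')$. Hence
\[
\mathcal I=Z_{U'}(\lambda,\kappa')Z_U(\lambda,\Pi)^{-1}B(v_0,v_0'),
\]
and we use \eqref{doub} again.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{RS}]
Write the component at $v$ of $\rho_1|\cdot|^{s_1}\times\dots\times\rho_t|\cdot|^{s_t}$ as $\chi_1\times\dots\times\chi_d$, with unramified characters $\chi_b$. The Whittaker function in \eqref{unf} is the Jacquet integral of the spherical section of this principal series, multiplied by $\prod L(1,\chi_b\chi_{b'}^{-1})$. This product is over the pairs $b<b'$ belonging to the same $\rho_i$, by the Casselman--Shalika formula.

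Insert the Jacquet integral in the integral at $v$ of \eqref{unf}. Since $\mathcal P$ is bounded on translates, the result converges absolutely for $\Re\,\chi_1\gg\dots\gg\Re\,\chi_d\gg0$. It is the composition of $d$ integrals of the kind in Lemma \ref{step}, one for each $\chi_b$. All are of type (1), except that in the second case the innermost one is of type (2). So its value is the value of $\mathcal P$ on the spherical vectors, multiplied by
\[
\prod_b\frac{L(\hf,\chi_b\times\kappa'_v)}{L(1,\chi_b\times\kappa_v)L(1,\chi_b^2)^\epsilon}\ \prod_{b<b'}\frac1{L(1,\chi_b\chi_{b'})L(1,\chi_b\chi_{b'}^{-1})} .
\]
By analytic continuation in the $\chi_b$, the resulting formula for the original integral holds whenever all the $\Re\,\chi_b$ are large. After multiplication by the Casselman--Shalika factors, this is the factor at $v$ of the product in Prop.~\ref{RS}. Integrating over the places outside $S$ one at a time completes the proof.
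\end{proof}

\end{document}
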